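\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{array}
\usepackage{thm-restate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\btt}{\mathrm{BTT}}
\newcommand{\eps}{\epsilon}

\title{Explicit Subspace Evasive Sets \\ with Optimal Intersection Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give an explicit algebraic construction of subspace evasive sets that matches the probabilistic method. More precisely, for any fixed $r$ and $\eps>0$, any finite field $\F_q$, and all large enough $n$, we construct in time $\poly(n,q)$ an encoder for a set of at least $q^{(1-\eps)n}$ points in $\F_q^n$ that meets every $r$-dimensional affine subspace in at most $(r+1)/\eps$ points. An intersection size of $O(r/\eps)$ persists for $r$ as large as $\Omega_\eps(\log n/\log\log n)$. We also show that the leading constant $1$ is best possible when $\eps$ is small and $r\gg\log(1/\eps)$. Earlier explicit constructions had intersection size exponential in $r$, or, in recent work of Brakensiek et al., $O(\frac r\eps\cdot\min\{r,\log\frac r\eps\})$. The same method gives explicit subspace designs whose cardinality and intersection bound are \emph{both} of the order achieved by random subspaces.

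Our set is the graph of a single polynomial map, and no search is involved in finding it. As in the work of Guo and Ron-Zewi (\emph{STOC}, 2021), each subspace to be evaded is described by a few elements of a large quotient of $\F_q[T]$. We observe that when this quotient is a field, a union bound can be replaced by a dimension count in a constant number of variables, and that suitable powers of $T$ can then stand in for random coefficients.
\end{abstract}

\section{Introduction}

A set $S\subseteq\F_q^n$ is \emph{$(r,c)$-subspace evasive} if $|S\cap V|\le c$ for every affine subspace $V\subseteq\F_q^n$ of dimension at most $r$. Two parameters measure the quality of such a set. The first is its size, which we would like to be at least $q^{(1-\eps)n}$ for a small $\eps>0$. The second is the \emph{intersection size} $c$, which we would like to be as small as possible. In addition, one would like $S$ to be \emph{explicit}, in the sense that it is the image of an injective map that can be computed deterministically in polynomial time.

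The trade-off between the two parameters is known up to a constant factor. A random set of size $q^{(1-\eps)n}$ has intersection size $O(r/\eps)$ \cite{Gur11,GW13}. Conversely, Sudakov and Tomon \cite{ST24} showed that $c=\Omega(r/\eps)$ is necessary when $\eps$ is small and $r$ is somewhat larger than $\log_2(1/\eps)$. The main problem has been to reach this bound explicitly.

\paragraph{Ramsey graphs and list decoding.}
Subspace evasive sets were introduced by Pudl\'ak and R\"odl \cite{PR04}, who used the case $q=2$ and $r=n/2$ to build bipartite Ramsey graphs. Interest in the case of \emph{constant} $r$ and $\eps$ came from list decoding. Guruswami \cite{Gur11} and Guruswami and Wang \cite{GW13} showed that the candidate messages of a folded Reed--Solomon code lie in an affine subspace of constant dimension. If messages are taken from a subspace evasive set, then the intersection size becomes a bound on the list size. They gave a randomized construction with $c=O(r/\eps)$, based on a random low-degree polynomial over an extension field, and asked for an explicit one.

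\paragraph{Explicit constructions.}
Dvir and Lovett \cite{DL12} gave the first explicit construction in this regime. Their set is a variety over a large field, and B\'ezout's theorem bounds its intersection size by $(r/\eps)^r$. Ben-Aroya and Shinkar \cite{BS14} reduced this to $(2/\eps)^r$ for constant $r$ and $\eps$.

The exponential dependence on $r$ was removed only recently, by Brakensiek, Chen, Cheraghchi, Goyal, Guruswami, Putterman, and Zhang \cite{BCC+26}. They find a short evasive set by a derandomized search, and apply it to each symbol of an outer subspace design code. For constant $r$ and $\eps$, this gives $c=O(\frac r\eps\cdot\min\{r,\log\frac r\eps\})$. The extra factor is due to the outer code, whose symbols may fail to tell the points apart unless its rate is low. Whether $c=O(r/\eps)$ can be achieved explicitly is Question 1 of \cite{BCC+26}.

\paragraph{Subspace designs.}
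A closely related object, introduced by Guruswami and Xing \cite{GX13}, is an \emph{$(r,s)$-subspace design}. This is a family of linear subspaces $H_a\subseteq\F_q^n$ such that $\sum_a\dim(W\cap H_a)\le s$ for every linear subspace $W$ of dimension at most $r$. A family of $q^{\Omega(\eps n)}$ random subspaces of co-dimension $\eps n$ achieves $s=O(r/\eps)$. The explicit designs of Guruswami and Kopparty \cite{GK16} have cardinality $q^{\Omega(\eps n/r)}$, with $s=O(r/\eps)$ over large fields and $s=O(r^2/\eps)$ over all fields. Later constructions \cite{GXY18,GGH26,GRSZ26,CDG26} focus on improving the parameters over small fields. To our knowledge, none of them attains both the cardinality and the intersection bound of a random family.

\subsection{Our results}

Our main result answers the above question for all constant $r$ and $\eps$, and over every finite field. It also allows $r$ to grow almost logarithmically with $n$.

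\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every prime power $q$, every $\eps\in(0,1)$, and every positive integer $r$.
\begin{enumerate}
\item For every $n\ge(2r/\eps)^{Cr/\eps^2}$, there is a set $S\subseteq\F_q^n$ of size at least $q^{(1-\eps)n}$ such that $|S\cap V|\le 8(\dim V+1)/\eps$ for every affine subspace $V$ of dimension at most $r$.
\item For every $n$ that is large enough in terms of $r$ and $\eps$, there is an $(r,\lfloor(r+1)/\eps\rfloor)$-subspace evasive set $S\subseteq\F_q^n$ of size at least $q^{(1-\eps)n}$.
\end{enumerate}
Moreover, in both cases $S$ is the graph $\{(x,g(x))\}$ of a function $g$ that can be computed deterministically in time $\poly(n,q)$.
\end{thm}

Since $S$ is a graph, both encoding and testing membership take time $\poly(n,q)$. The bound in the second item is tight even in its leading constant, as the following sharpening of the lower bound of \cite{ST24} shows.

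\begin{restatable}[Lower bound]{thm}{lowerbd}\label{thm:lower}
Let $0<\eps<\eta<1$, let $r$ be a positive integer, and let $n$ be large enough in terms of $\eps,\eta,r$. If $S\subseteq\F_q^n$ is $(r,c)$-subspace evasive and $|S|\ge q^{(1-\eps)n}$, then
\[
c\ge\frac{1-\eta}{\eps}\cdot\left(r-\frac2\eta-\log_2\frac1\eps\right).
\]
\end{restatable}

Taking $\eta=\max\{2\eps,r^{-1/2}\}$, we see that for large $n$ the best possible intersection size is $(1+o(1))r/\eps$ as $\eps\to0$ and $r/\log(1/\eps)\to\infty$, and that it is attained explicitly. Our method also applies to subspace designs.

\begin{restatable}[Explicit subspace design]{thm}{design}\label{thm:design}
There is an absolute constant $C$ such that for every prime power $q$, every $\eps\in(0,1)$, every positive integer $r$, and every $n\ge(2r/\eps)^{Cr^4/\eps^2}$, there is a family of at least $q^{\eps n/9}$ linear subspaces $H_a\subseteq\F_q^n$, each of co-dimension at most $\eps n$, such that
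\[
\sum_a\dim(W\cap H_a)\le\frac{10}{\eps}\cdot\dim W
\]
for every linear subspace $W$ of dimension at most $r$. Moreover, given the index $a$, a basis for $H_a$ can be found deterministically in time $\poly(n,q)$.
\end{restatable}

The exponent of the cardinality is optimal up to a constant factor: every nonzero vector lies in at most $10/\eps$ members of such a family, so there can be only $O(q^{\eps n}/\eps)$ members.

We stress that Theorems \ref{thm:main} and \ref{thm:design} require $n$ to be exponentially large in $r$. They cover the regime that arises in list decoding and is studied in \cite{BS14,BCC+26}. They do not improve on \cite{DL12} when $r$ is much larger than $\log n$, and they say nothing about the regime $r=n/2$ of \cite{PR04}. Table \ref{tab:sets} compares the bounds.

\begin{table}[htb]
\centering
\begin{tabular}{|m{4.8cm}|c|m{4.8cm}|}
\hline
\textbf{Set} & \textbf{Intersection size $c$} & \textbf{Notes}\\ \hline\hline
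Random set or random polynomial \cite{Gur11,GW13} & $O(r/\eps)$ & Randomized\\ \hline\hline
Dvir--Lovett \cite{DL12} & $(r/\eps)^r$ & Large fields\\ \hline
Ben-Aroya--Shinkar \cite{BS14} & $(2/\eps)^r$ & Constant $r,\eps$\\ \hline
Brakensiek et al.\ \cite{BCC+26} & $O\left(\frac r\eps\cdot\min\{r,\log\frac r\eps\}\right)$ & Constant $r,\eps$\\ \hline\hline
\textbf{This work} & $\lfloor(r+1)/\eps\rfloor$ & Constant $r,\eps$\\ \hline
\textbf{This work} & $8(r+1)/\eps$ & $\frac r{\eps^2}\log\frac{2r}\eps\le\frac1C\log n$\\ \hline
\end{tabular}
\caption{$(r,c)$-subspace evasive sets of size at least $q^{(1-\eps)n}$ in $\F_q^n$. All rows except the first are explicit.}
\label{tab:sets}
\end{table}

\section{Techniques}\label{sec:tech}

Our way of counting has a parallel in the work of Guo and Ron-Zewi \cite{GR22} on list decoding over constant-size alphabets. They needed a large subspace of $\F_q^{km}$ that has small intersection with the image of every \emph{block-triangular-Toeplitz} ($\btt$) matrix, made of $k\times k$ blocks of size $m\times r$. Such an image has dimension $kr$, which grows with $k$. Their key point is that it nevertheless has a short description. A $\btt$ matrix is just an $m\times r$ matrix over the ring $\F_q[T]/(T^k)$, so it is specified by $mr$ ring elements, however large $k$ is. This is what allows a random subspace to evade all $\btt$ images \cite[Lemma 2.4]{GR22}. To make the construction explicit, they search for such a subspace at a tiny value of $k$, and then compose it with subspace designs.

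Arbitrary subspaces of small dimension have a similarly short description. Throughout the paper, we let
\[
\K=\F_q[T]/(E(T)),
\]
where $E$ is monic and irreducible of degree $k$, and we let $\theta\in\K$ be the class of $T$. By a theorem of Shoup \cite{Sho90}, an irreducible polynomial of any given degree $k$ over $\F_q$ can be found deterministically in time $\poly(k,q)$. View $\F_q^n$ as $\K^w$, where $w\approx1/\eps$ is a constant and $k\approx n/w$. An $r$-dimensional affine subspace is then specified by $(r+1)w$ elements of $\K$, and this number does not depend on $n$.

The benefit of taking $E$ irreducible is that $\K$ is a field, so we can count dimensions instead of taking a union bound. We will see that a dimension count with constantly many parameters can be derandomized directly. This avoids composition, and with it the loss that composition causes in \cite{BCC+26}. We now describe the two ingredients.

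\subsection{Independent coefficients}

The first ingredient is a substitute for a random vector of coefficients.

\begin{defi}[Independent vector]
A vector $\xi\in\K^M$ is \emph{$D$-independent} if $Q(\xi)\neq0$ for every nonzero polynomial $Q\in\F_q[Z_1,\dots,Z_M]$ of total degree less than $D$.
\end{defi}

Such vectors are given by the classical Kronecker substitution.

\begin{restatable}{lem}{kronecker}\label{lem:kronecker}
If $k\ge D^M$, then $\xi=(\theta,\theta^D,\theta^{D^2},\dots,\theta^{D^{M-1}})\in\K^M$ is $D$-independent.
\end{restatable}

Suppose now that an adversary picks $p$ parameters in $\K$, and that these determine a system of $h$ linear equations in the coefficients. A random vector satisfies $h$ independent equations with probability $|\K|^{-h}$, so if $h>p$ it is unlikely to satisfy any of the $|\K|^p$ systems. The next lemma says that an independent vector behaves in the same way.

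\begin{restatable}[Counting lemma]{lem}{counting}\label{lem:counting}
Let $M,h,p,d$ be positive integers with $h>p$. Let $G$ be an $h\times M$ matrix and $\gamma$ a vector of length $h$, whose entries are polynomials of total degree at most $d$ in $\F_q[U_1,\dots,U_p]$. Suppose that $\xi\in\K^M$ is $D$-independent for some
\[
D\ge2M\cdot(M^2d)^{p/(h-p)}.
\]
Then there is no $u\in\K^p$ such that $G(u)$ has rank $h$ and $G(u)\cdot\xi=\gamma(u)$.
\end{restatable}

The bound on $D$ depends on neither $k$ nor $q$, and the same $\xi$ works for all choices of $G$ and $\gamma$. We prove both lemmas in Section \ref{sec:counting}. The technique behind them comes from algebraic complexity. Playing the growth of monomials in rapidly increasing powers against the number of parameters goes back to Shoup and Smolensky \cite{SS97}, and the way we find an annihilating polynomial of low degree follows Kumar and Volk \cite{KV22}.

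\subsection{Graphs of polynomial maps}

The second ingredient is a family of maps $g:\K^m\to\K^b$ that depends linearly on a small number of coefficients, and can take arbitrary values on any $L$ points. We use the family behind the randomized construction of \cite{GW13}: identify $\K^m$ with an extension field of $\K$, evaluate a univariate polynomial of degree less than $L$, and keep one coordinate of the result. Doing this $b$ times gives $g$. Random polynomial maps were used for evasive sets also in \cite{ST24}, following the random algebraic method of Bukh \cite{Buk15}.

Suppose that $L$ points $(x,g(x))$ lie in the $\F_q$-span of $\rho$ vectors. This imposes $bL$ independent linear equations on the coefficients of $g$. The $\rho$ vectors contribute $\rho(m+b)$ parameters in $\K$. Crucially, the positions of the $L$ points within the span contribute none: they are given by elements of $\F_q$, so they can be absorbed into the polynomials $G$ and $\gamma$. Hence Lemma \ref{lem:counting} applies as soon as $L>\rho(m+b)/b$. Since $b/(m+b)$ plays the role of $\eps$, this is the bound we are after. We prove the following theorem in Section \ref{sec:sets}.

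\begin{restatable}[Evasive graph]{thm}{graphthm}\label{thm:graph}
Let $m,b,L,D,k$ be positive integers, let $M=bmL$, and suppose that $\gcd(k,m)=1$ and $k\ge D^M$. There is a function $g:\F_q^{km}\to\F_q^{kb}$, computable deterministically in time $\poly(k,M,q)$, with the following property. Let $\rho$ and $L'\le L$ be positive integers such that $h=bL'$ and $p=\rho(m+b)$ satisfy
\begin{equation}\label{eq:cond}
h>p\qquad\text{and}\qquad D\ge2M\cdot(M^2L)^{p/(h-p)}.
\end{equation}
Then every $\F_q$-linear subspace of dimension at most $\rho$ contains fewer than $L'$ points of the graph of $g$.
\end{restatable}

For subspace designs we go one step further, and replace the test subspace $W$ by its $\K$-span. This is the analogue over $\K$ of a $\btt$ image. We use Lemma \ref{lem:counting} to evade all $\K$-subspaces of small dimension, and then show that no loss is incurred in returning to $W$.

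\subsection{Proof of Main Theorem \ref{thm:main}}

Theorem \ref{thm:main} now follows from Theorem \ref{thm:graph} by a choice of parameters.

\begin{proof}[Proof of Theorem \ref{thm:main}]
In each of the two items we choose $m,b,L,D$ depending only on $r$ and $\eps$, and set $M=bmL$. Let $k$ be the largest integer with $k\le n/(m+b)$ and $k\equiv1\pmod m$. Then $\gcd(k,m)=1$ and $k>n/(m+b)-m$. Suppose that
\begin{equation}\label{eq:n}
n\ge(m+b)(D^M+m)\qquad\text{and}\qquad\frac{bn}{m+b}+m^2\le\eps n.
\end{equation}
By the first inequality, $k\ge D^M$. Let $S\subseteq\F_q^n$ be the graph of the function given by Theorem \ref{thm:graph}, padded with $n-k(m+b)$ zero coordinates. By the second inequality, $km>n-\frac{bn}{m+b}-m^2\ge(1-\eps)n$, so $|S|=q^{km}\ge q^{(1-\eps)n}$. The function can be computed in time $\poly(n,q)$.

Deleting the padding is a linear map that is injective on $S$, and an affine subspace of dimension $t$ lies in a linear subspace of dimension at most $t+1$. Therefore $|S\cap V|<L'$ for every affine subspace $V$ of dimension at most $t$, whenever $\rho=t+1$ and $L'\le L$ satisfy \eqref{eq:cond}.

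For the first item, let $b=1$, $m=\lceil2/\eps\rceil$, $L=2(r+1)(m+1)$, and $D=2M^3L$. Then $M=O(r/\eps^2)$, $D\le2M^4$, and $b/(m+b)\le\eps/2$. So \eqref{eq:n} holds for $n\ge(2r/\eps)^{Cr/\eps^2}$ if $C$ is a large enough absolute constant. Given $V$ of dimension $t\le r$, take $\rho=t+1$ and $L'=2(t+1)(m+1)\le L$. Then $h=2p$, so \eqref{eq:cond} holds. As $m+1\le4/\eps$, we get $|S\cap V|<8(t+1)/\eps$.

For the second item, let $L=\lfloor(r+1)/\eps\rfloor+1$, so that $(r+1)/L<\eps$. Choose positive integers $b,m$ with
\[
\frac{r+1}{L}<\frac{b}{m+b}<\eps,
\]
and let $D=2M(M^2L)^{(r+1)(m+b)}$. Then \eqref{eq:n} holds for all $n$ that are large enough in terms of $r$ and $\eps$. For $\rho=r+1$ and $L'=L$ we have $h-p\ge1$, so \eqref{eq:cond} holds. Hence $S$ is $(r,L-1)$-subspace evasive.
\end{proof}

\paragraph{Open problems.}
Three questions are left open by this work.
\begin{enumerate}
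\item Is there an explicit construction with intersection size $\poly(r/\eps)$ when $r=n^{\Omega(1)}$? Our argument needs exponentially many monomials in $\theta$ to be linearly independent, so it does not reach beyond $r\approx\log n$. The case $q=2$ and $r=n/2$, with $c=O(n)$ and $|S|=2^{\Omega(n)}$, would give optimal bipartite Ramsey graphs up to constant factors \cite{PR04}.
\item What is the best intersection size when $r$ is smaller than $\log_2(1/\eps)$? Theorem \ref{thm:lower} is vacuous there, and for $r=1$ it is known that the probabilistic bound can be beaten (see the discussion in \cite{BCC+26}).
\item Given $V$, can $S\cap V$ be listed in time $\poly(n,q)$? Going over all points of $V$ takes time $q^r\cdot\poly(n,q)$.
\end{enumerate}

\paragraph{Organization.}
Section \ref{sec:counting} proves Lemmas \ref{lem:kronecker} and \ref{lem:counting}. Section \ref{sec:sets} constructs the evasive graph (Theorem \ref{thm:graph}) and deduces a corollary for varieties. Section \ref{sec:design} constructs the subspace designs (Theorem \ref{thm:design}), and Section \ref{sec:lower} proves the lower bound (Theorem \ref{thm:lower}).

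\section{Independent coefficients}\label{sec:counting}

We begin with the existence of explicit independent vectors.

\kronecker*

\begin{proof}
Let $Q\in\F_q[Z_1,\dots,Z_M]$ be nonzero of total degree less than $D$. The substitution $Z_j\mapsto T^{D^{j-1}}$ sends the monomial $\prod_jZ_j^{e_j}$ to $T^e$, where $e$ has digits $e_1,\dots,e_M$ in base $D$. Distinct monomials of $Q$ therefore go to distinct powers of $T$, and we obtain a nonzero polynomial in $\F_q[T]$ of degree less than $D^M\le k$. This polynomial is not divisible by $E$, so $Q(\xi)\ne0$.
\end{proof}

Next we prove the counting lemma. The idea is to solve the system for $h$ of the coefficients. This expresses all $M$ coefficients in terms of only $M-h+p<M$ quantities, which forces a polynomial relation among them.

\counting*

\begin{proof}
Suppose that such a point $u$ exists. In particular, $h\le M$. After reordering the coordinates, we may write $G=(G_1\mid G_2)$, where $G_1$ is an $h\times h$ matrix and $G_1(u)$ is invertible. Split $\xi=(\xi_1,\xi_2)$ accordingly, and let $Z=(Z_1,Z_2)$ be $M$ variables, split in the same way into a tuple $Z_1$ of length $h$ and a tuple $Z_2$ of length $M-h$. Define
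\[
\Delta(U)=\det G_1(U),\qquad N(U,Z_2)=\mathrm{adj}(G_1(U))\cdot\bigl(\gamma(U)-G_2(U)Z_2\bigr).
\]
The polynomial $\Delta$ and the $h$ entries of $N$ have coefficients in $\F_q$ and degree at most $hd$ in $U$. The entries of $N$ have degree at most $1$ in $Z_2$. Since $G_1(u)\xi_1=\gamma(u)-G_2(u)\xi_2$, we have
\begin{equation}\label{eq:cramer}
\Delta(u)\ne0\qquad\text{and}\qquad N(u,\xi_2)=\Delta(u)\cdot\xi_1.
\end{equation}

Let $\kappa=\lfloor(M^2d)^{p/(h-p)}\rfloor+1$ and $t=M(\kappa-1)$. Then $t<D$ and
\begin{equation}\label{eq:kappa}
\kappa^{h-p}>(M^2d)^p.
\end{equation}
Let $\mathcal P$ be the space of polynomials in $\F_q[Z]$ of total degree at most $t$. Define an $\F_q$-linear map $\Psi:\mathcal P\to\F_q[U,Z_2]$ by its action on monomials,
\[
\Psi\bigl(Z_1^\alpha Z_2^\beta\bigr)=\Delta^{t-|\alpha|}\cdot N^\alpha\cdot Z_2^\beta,
\]
where $\alpha,\beta$ are multi-indices with $|\alpha|+|\beta|\le t$.

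\begin{claim}\label{clm:kernel}
The map $\Psi$ has a nonzero kernel.
\end{claim}

\begin{proof}
Every polynomial in the image of $\Psi$ has degree at most $thd$ in $U$ and at most $t$ in $Z_2$. As $h\le M$, we have $thd+1\le\kappa M^2d$. So the image has dimension at most
\[
(\kappa M^2d)^p\cdot\binom{M-h+t}{M-h}.
\]
On the other hand,
\[
\dim\mathcal P=\binom{M+t}{M}=\binom{M-h+t}{M-h}\prod_{i=M-h+1}^{M}\left(1+\frac ti\right)\ge\kappa^h\cdot\binom{M-h+t}{M-h}.
\]
By \eqref{eq:kappa}, $\kappa^h>(\kappa M^2d)^p$. Hence $\dim\mathcal P$ exceeds the dimension of the image.
\end{proof}

Let $Q\ne0$ be in the kernel of $\Psi$. Evaluating $\Psi(Q)$ at $(u,\xi_2)$ and using \eqref{eq:cramer} gives
\[
0=\Psi(Q)(u,\xi_2)=\Delta(u)^t\cdot Q(\xi_1,\xi_2).
\]
So $Q(\xi)=0$. As $Q$ has total degree at most $t<D$, this contradicts the $D$-independence of $\xi$.
\end{proof}

\section{Explicit subspace evasive sets}\label{sec:sets}

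In this section we prove Theorem \ref{thm:graph}. We first set up the family of polynomial maps, and then substitute independent coefficients into it.

\subsection{The interpolating map $\mu$}

The following lemma provides a short list of polynomials whose linear combinations can take any values on any $L$ points. In order to apply Lemma \ref{lem:counting}, it is important that these polynomials have coefficients in $\F_q$.

\begin{lem}\label{lem:mu}
Let $m,L$ be positive integers with $\gcd(k,m)=1$. There is a tuple $\mu$ of $mL$ polynomials in $m$ variables over $\F_q$, each of total degree less than $L$, such that for any $L'\le L$ distinct points $x_1,\dots,x_{L'}\in\K^m$, the vectors $\mu(x_1),\dots,\mu(x_{L'})\in\K^{mL}$ are linearly independent over $\K$. Moreover, given $x\in\K^m$, the vector $\mu(x)$ can be computed in time $\poly(k,m,L,q)$.
\end{lem}

\begin{proof}
Let $F\in\F_q[Y]$ be monic and irreducible of degree $m$. Since $\gcd(k,m)=1$, it remains irreducible over $\K$ \cite[Chapter 3]{LN97}, so $\K'=\K[Y]/(F(Y))$ is a field. Identify $\K^m$ with $\K'$ using the basis $1,Y,\dots,Y^{m-1}$, and let $\pi:\K'\to\K$ return the coefficient of $1$ in this basis. For $0\le i<m$ and $0\le j<L$, define
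\[
\mu_{i,j}(x)=\pi(Y^ix^j).
\]
Since $F$ has coefficients in $\F_q$, each $\mu_{i,j}$ is given by a polynomial over $\F_q$ of degree at most $j$ in the $m$ coordinates of $x$. It can be evaluated by arithmetic in $\K'$ within the stated time.

For $z=(z_{i,j})\in\K^{mL}$, let $P_z(X)=\sum_{j}\bigl(\sum_iz_{i,j}Y^i\bigr)X^j\in\K'[X]$. As $\pi$ is $\K$-linear,
\[
\langle z,\mu(x)\rangle=\pi(P_z(x)).
\]
Every polynomial over $\K'$ of degree less than $L$ equals $P_z$ for some $z$. So by Lagrange interpolation, for each $\ell\in[L']$ there is a $z$ such that $P_z(x_\ell)=1$ and $P_z(x_{\ell'})=0$ for all $\ell'\ne\ell$. The functional $\langle z,\cdot\rangle$ is then $1$ on $\mu(x_\ell)$ and $0$ on the other vectors. This proves linear independence.
\end{proof}

\subsection{The function $g$}

\graphthm*

\begin{proof}
Identify $\F_q^{km}$ with $\K^m$ and $\F_q^{kb}$ with $\K^b$. Let $\mu:\K^m\to\K^{mL}$ be given by Lemma \ref{lem:mu}, and let $\xi\in\K^M$ be the $D$-independent vector of Lemma \ref{lem:kronecker}. Split $\xi$ into $b$ consecutive blocks $\xi^{(1)},\dots,\xi^{(b)}\in\K^{mL}$, and define
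\[
g(x)=\bigl(\langle\xi^{(1)},\mu(x)\rangle,\dots,\langle\xi^{(b)},\mu(x)\rangle\bigr).
\]
This function can be computed in time $\poly(k,M,q)$.

Let $\rho$ and $L'\le L$ satisfy \eqref{eq:cond}. Suppose that there are distinct $x_1,\dots,x_{L'}\in\K^m$ such that all the points $(x_\ell,g(x_\ell))$ lie in the $\F_q$-span of $\rho$ vectors $(v_1,y_1),\dots,(v_\rho,y_\rho)\in\K^m\times\K^b$. Then there are scalars $\lambda_{\ell,j}\in\F_q$ with
\[
x_\ell=\sum_{j=1}^\rho\lambda_{\ell,j}v_j\qquad\text{and}\qquad g(x_\ell)=\sum_{j=1}^\rho\lambda_{\ell,j}y_j\qquad\text{for all }\ell\in[L'].
\]
By the definition of $g$, this means that
\begin{equation}\label{eq:system}
\Bigl\langle\xi^{(i)},\ \mu\Bigl(\sum_{j=1}^\rho\lambda_{\ell,j}v_j\Bigr)\Bigr\rangle=\sum_{j=1}^\rho\lambda_{\ell,j}(y_j)_i\qquad\text{for all }i\in[b],\ \ell\in[L'].
\end{equation}

Fix the scalars $\lambda_{\ell,j}$, and let $u\in\K^p$ list the $p=\rho(m+b)$ coordinates of $v_1,y_1,\dots,v_\rho,y_\rho$. Then \eqref{eq:system} is a system $G(u)\cdot\xi=\gamma(u)$ of $h=bL'$ linear equations in $\xi$. The scalars $\lambda_{\ell,j}$ and the coefficients of $\mu$ all lie in $\F_q$. So the entries of $G$ and $\gamma$ are polynomials over $\F_q$, of total degree at most $L$.

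The matrix $G(u)$ is block-diagonal with $b$ blocks, and the rows of each block are $\mu(x_1),\dots,\mu(x_{L'})$. By Lemma \ref{lem:mu}, it has rank $bL'=h$. In view of \eqref{eq:cond}, this contradicts Lemma \ref{lem:counting} with $d=L$.
\end{proof}

\subsection{Evading varieties}

Dvir, Koll\'ar, and Lovett \cite{DKL14} extended the construction of \cite{DL12} to sets that evade varieties of bounded dimension and degree, with an intersection size that is exponential in the dimension. The first item of Theorem \ref{thm:main} gives a bound that is linear in each parameter. Here the degree of a variety is the sum of the degrees of its irreducible components.

\begin{cor}\label{cor:variety}
Let $r,d$ be positive integers, and let $S\subseteq\F_q^n$ be the set given by the first item of Theorem \ref{thm:main}, with $r+d$ in place of $r$. Then $|S\cap X|\le8d(r+1)/\eps$ for every affine variety $X\subseteq\overline{\F}_q^{\,n}$ of dimension at most $r$ and degree at most $d$.
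\end{cor}

\begin{proof}
Let $X_i$ be an irreducible component of $X$, of degree $d_i$. An irreducible variety of dimension at most $r$ and degree $d_i$ lies in an affine subspace of dimension at most $r+d_i-1$ (see, e.g., \cite[Lecture 18]{Har92}). Affine independence does not change under field extension, so $X_i\cap\F_q^n$ lies in an affine subspace of $\F_q^n$ of dimension at most $r+d_i-1$. Hence $|S\cap X_i|\le8(r+d_i)/\eps\le8d_i(r+1)/\eps$. Summing over $i$ gives the bound.
\end{proof}

\section{Explicit subspace designs}\label{sec:design}

In this section we prove Theorem \ref{thm:design}, which we recall.

\design*

The members of our design will be $\K$-linear subspaces of $\K^m$. We first show that it suffices to test such a design against $\K$-linear subspaces, and then construct it using Lemma \ref{lem:counting}.

\subsection{From $\K$-subspaces to $\F_q$-subspaces}

The proof of the next lemma is the standard argument for the uniqueness of a maximal destabilizing subobject, due to Harder and Narasimhan \cite{HN75}.

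\begin{lem}\label{lem:descent}
Let $(H_a)_a$ be a finite family of $\K$-linear subspaces of $\K^m$. Suppose that
\[
\sum_a\dim_\K(U\cap H_a)\le A\cdot\dim_\K U
\]
for every $\K$-linear subspace $U$ with $\dim_\K U\le r$. Then $\sum_a\dim_{\F_q}(W\cap H_a)\le A\cdot\dim_{\F_q}W$ for every $\F_q$-linear subspace $W$ with $\dim_{\F_q}W\le r$.
\end{lem}

\begin{proof}
Let $U$ be the $\K$-span of $W$, so that $\dim_\K U\le r$. For an $\F_q$-linear subspace $X\subseteq U$, define
\[
\Phi(X)=\sum_a\dim_{\F_q}(X\cap H_a)-A\cdot\dim_{\F_q}X.
\]
Since $(X+X')\cap H_a$ contains $(X\cap H_a)+(X'\cap H_a)$, we have
\[
\Phi(X+X')+\Phi(X\cap X')\ge\Phi(X)+\Phi(X').
\]
It follows that the sum of two maximizers of $\Phi$ is again a maximizer. So there is a maximizer $X^*$ that contains all the others.

Multiplication by a nonzero $\beta\in\K$ preserves $U$ and every $H_a$. Thus $\beta X^*$ is also a maximizer, and $\beta X^*\subseteq X^*$. This shows that $X^*$ is a $\K$-linear subspace of $U$. By assumption,
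\[
\Phi(W)\le\Phi(X^*)=k\cdot\Bigl(\sum_a\dim_\K(X^*\cap H_a)-A\cdot\dim_\K X^*\Bigr)\le0.\qedhere
\]
\end{proof}

\subsection{The subspaces $H_a$}

\begin{proof}[Proof of Theorem \ref{thm:design}]
Set
\[
b=4r,\qquad m=\lceil8r/\eps\rceil,\qquad A=\lceil m/r\rceil,\qquad L=Ar,\qquad M=bmrL,
\]
and let $D=2M\cdot\bigl(M^2(L+1)\bigr)^3$. Then $m\le9r/\eps$, $A\le10/\eps$, and $M=O(r^4/\eps^2)$. Let $k$ be the smallest integer with $k\ge n/m$ and $k\equiv1\pmod r$. If $C$ is a large enough absolute constant, the assumption on $n$ gives $k\ge D^M$ and $k\le2n/m$.

Let $\mu:\K^r\to\K^{rL}$ be given by Lemma \ref{lem:mu}, with $r$ in place of $m$. Let $\xi\in\K^M$ be the $D$-independent vector of Lemma \ref{lem:kronecker}, and split it into blocks $\xi^{(i,j)}\in\K^{rL}$ for $i\in[b]$ and $j\in[m]$. For each index $a\in\K^r$, define
\[
H_a=\Bigl\{w\in\K^m\ :\ \sum_{j=1}^m\langle\xi^{(i,j)},\mu(a)\rangle\cdot w_j=0\ \text{ for all }i\in[b]\Bigr\}.
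\]

\begin{claim}\label{clm:design}
Every $\K$-linear subspace $U\subseteq\K^m$ of dimension $\rho\le r$ satisfies $\sum_a\dim_\K(U\cap H_a)\le A\rho$.
\end{claim}

\begin{proof}
Suppose not, so that $\rho\ge1$, and let $L'=A\rho\le L$. Taking vectors from bases of the spaces $U\cap H_a$, we find $L'$ pairs $(a_\ell,w_\ell)$ with $w_\ell\in U\cap H_{a_\ell}$, such that vectors $w_\ell$ with the same index $a_\ell$ are linearly independent over $\K$. Fix a basis $v_1,\dots,v_\rho$ of $U$, and write $w_\ell=\sum_{e=1}^\rho\lambda_{\ell,e}v_e$ with $\lambda_{\ell,e}\in\K$.

Let $u\in\K^p$ list the coordinates of all the $v_e$, all the $a_\ell$, and all the scalars $\lambda_{\ell,e}$. Since $m\le Ar$ and $\rho\le r$,
\[
p=\rho m+rL'+\rho L'\le3rL'.
\]
The conditions $w_\ell\in H_{a_\ell}$ form a system $G(u)\cdot\xi=0$ of $h=bL'=4rL'$ linear equations in $\xi$. Identifying $\K^M$ with $\K^b\otimes\K^m\otimes\K^{rL}$, the row of $G(u)$ indexed by $(i,\ell)$ is
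\[
\mathbf e_i\otimes w_\ell\otimes\mu(a_\ell),
\]
where $\mathbf e_i$ is the $i$-th unit vector. So the entries of $G$ are polynomials over $\F_q$ of total degree at most $L+1$.

There are at most $L$ distinct indices among the $a_\ell$, and by Lemma \ref{lem:mu} their images under $\mu$ are linearly independent. For each such index, the corresponding vectors $\mathbf e_i\otimes w_\ell$ are linearly independent. Hence $G(u)$ has rank $h$. As $h>p$ and $p/(h-p)\le3$, this contradicts Lemma \ref{lem:counting} with $d=L+1$.
\end{proof}

By Claim \ref{clm:design} and Lemma \ref{lem:descent}, every $\F_q$-linear subspace $W\subseteq\K^m$ of dimension at most $r$ satisfies $\sum_a\dim_{\F_q}(W\cap H_a)\le\frac{10}\eps\dim_{\F_q}W$. Since $km\ge n$, we may view $\F_q^n$ as an $\F_q$-linear subspace of $\K^m$ and replace each $H_a$ by $H_a\cap\F_q^n$. This does not change the sum for $W\subseteq\F_q^n$.

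The resulting subspaces have co-dimension at most $bk\le8rn/m\le\eps n$, and the number of indices is $q^{kr}\ge q^{nr/m}\ge q^{\eps n/9}$. Given $a$, the equations defining $H_a$ can be written down and solved in time $\poly(n,q)$.
\end{proof}

\section{The lower bound}\label{sec:lower}

Finally, we prove Theorem \ref{thm:lower}. As in \cite{ST24}, we show that a dense set contains a product-like configuration, which has many points but small dimension. We find it by the translation argument familiar from Szemer\'edi's cube lemma, and choose the side lengths so that their product is just below $1/\eps$.

\lowerbd*

\begin{proof}
We may assume that the right-hand side is positive. Let $e\ge0$ be the largest integer with $2^e<\eta/\eps$, and let $s=\lceil2^{-e}/\eps\rceil-1$. Since $1/\eta<2^{-e}/\eps\le2/\eta$, we have $1\le s<2/\eta$. The integer $J=2^es$ satisfies
\[
\frac{1-\eta}\eps<\frac1\eps-2^e\le J<\frac1\eps.
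\]
Let $t=r+2-s-e$. Then $t\ge r-2/\eta-\log_2(1/\eps)>0$. It suffices to find $tJ$ points of $S$ in an affine subspace of dimension at most $r$.

Let $s_0=s$ and $s_1=\dots=s_e=2$, and let $w=s+2e$ be their sum. For $i=0,\dots,e$, let $B_i$ be a tuple of $s_i$ vectors in $\F_q^n$, where all $w$ vectors are chosen uniformly and independently. Define $S_0=S$ and
\[
S_{i+1}=\{x\in\F_q^n\ :\ x+v\in S_i\text{ for all }v\in B_i\},
\]
and let $\alpha_i=|S_i|/q^n$. Conditioned on $B_0,\dots,B_{i-1}$, each $x$ lies in $S_{i+1}$ with probability $\alpha_i^{s_i}$. By convexity, $\E[\alpha_{i+1}]=\E[\alpha_i^{s_i}]\ge\E[\alpha_i]^{s_i}$. Therefore
\[
\E[\alpha_{e+1}]\ge\alpha_0^J\ge q^{-\eps Jn}.
\]
The $w$ vectors are linearly dependent with probability at most $q^{w-n}$. So there is a linearly independent choice for which $|S_{e+1}|\ge q^{(1-\eps J)n}-q^w$. As $\eps J<1$, for large enough $n$ we have $(1-\eps J)n\ge w+t+1$, and then $|S_{e+1}|>q^{w+t}$.

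We can thus pick $x_1,\dots,x_t\in S_{e+1}$, one at a time, that are linearly independent together with the $w$ vectors. By the definition of the sets $S_i$, all the points
\[
x_j+v_0+v_1+\dots+v_e\qquad(j\in[t],\ v_i\in B_i)
\]
lie in $S$. By linear independence, these are $tJ$ distinct points. Their affine span has dimension at most $(t-1)+\sum_{i=0}^e(s_i-1)=t+s+e-2=r$, as required.
\end{proof}

\end{document}
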